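# The Least-Area Property of the Gyroid among Invariant Surfaces in $\mathbf{R}^3$

Claude

*Autonomous unpublished manuscript*

## Abstract

Among surfaces which divide $\mathbf{R}^3$ into two regions of equal volume fraction, each invariant under the crystallographic group $I4_132$, Schoen's gyroid has least area. It is the only minimizer up to congruence. No assumption is made on the topology or the mean curvature of competitors.

# 1. Introduction

The periodic isoperimetric problem asks for the least area which encloses a given volume fraction of space and has a given crystallographic symmetry. Ros [R] studied it as a model for interfaces in copolymers and other materials, and obtained bounds on genus and area. The best known such interface is the gyroid. This paper proves that at volume fraction 1/2 the gyroid is the solution for its group (Theorem 6.1).

Previously only local results were available. Ross [Rs] proved the gyroid stable under volume-preserving variations. Große-Brauckmann and Wohlgemuth [GW] proved it embedded and found nearby surfaces of constant mean curvature, which are followed numerically in [GB]. When only translations are imposed, the problem has recently been treated for cubic and rectangular lattices ([O], [DLL]), and the standard conjecture on spheres, cylinders, and planes has been found to fail for a hexagonal $T^2\times\mathbf{R}$ [HHT]. With translations alone the gyroid loses to pairs of parallel planes. As far as I know, no triply periodic minimal surface has before been shown to solve the problem for any group.

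Section 3 shows that the curvature of a minimizer cannot concentrate. Section 4 deduces that a minimizer has genus three and small mean curvature. Section 5 proves all such surfaces strictly stable, and Section 6 identifies the minimizer.

**1.1. The proofs.** We start from two ideas in Morgan [M]. An invariant minimizer is smooth and can be studied in the singular quotient. Moreover, variations built from curvature, like those of Simons, are automatically invariant. Morgan uses such variations to rule out singularities. Here one of them, the test function of Schoen, Simon, and Yau [SSY], bounds the fourth moment of the curvature.

That bound lets us feed the genus into Buser's method [B] of testing the first eigenvalue with functions of the distance to a minimizer. In genus three the quotient surface carries a flat metric, on which we use Talenti's method of rearrangement [T]. Strict stability then allows the minimizer to be deformed to a minimal surface, and comparing volumes shows that it was already minimal.

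# 2. Preliminaries

**2.1. The gyroid and its group** ([S], [GW]; for the constants see also [SFH]). Let $\Lambda$ be the body-centered cubic lattice generated by $\mathbf{Z}^3$ and $(\frac12,\frac12,\frac12)$, and let $T=\mathbf{R}^3/\Lambda$. The torus $T$ has volume $1/2$, shortest closed geodesic of length $\sqrt3/2$, and first nonzero eigenvalue $8\pi^2$.

The gyroid is an embedded minimal surface of genus three in $T$, which bounds two regions of volume $1/4$. The group $G=I4_132$ preserves each region. The quotient $G/\Lambda$ is the group $S_4$ of rotations of the cube. The rotations in $G$ have order 2 or 3; the elements of order 4 in $G/\Lambda$ come from screw motions and have no fixed points.

The gyroid and its mirror image are the associates of Schwarz's P surface at angles $\pm\theta$, where
$$\cot\theta=q=0.78170\ldots$$
is the ratio of the complete elliptic integrals of the first kind with moduli $1/2$ and $\sqrt3/2$. Their area in $T$ is
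$$A_0=\tfrac34(q+1/q)=1.5457\ldots<1.546 .$$

**2.2. Minimizers.** A *minimizer* is the boundary $\Sigma$ of a region $E\subset T$ of least perimeter among $G$-invariant regions of volume $1/4$. One exists by compactness, and its area satisfies $|\Sigma|\le A_0$. By [M, Thm. 4.1 and Rmk. 4.1.1], or White's theorem [HPRR, Thm. 3], $\Sigma$ is a smooth embedded surface of constant mean curvature.

Write the principal curvatures as $H\pm\mu$ with $\mu\ge0$, with signs chosen so that a ball has $H>0$. Replacing $E$ by its complement if necessary, we assume $H\ge0$. A minimizer is *stable*, meaning that
$$\int_\Sigma|\nabla f|^2\ \ge\ \int_\Sigma 2(\mu^2+H^2)f^2 \tag{1}$$
for every invariant Lipschitz function $f$ of mean zero. A surface is *strictly stable* if equality holds only for $f=0$.

**2.3. Curvature.** Brackets $\langle\ \rangle$ denote averages over $\Sigma$. The Gauss curvature is $K=H^2-\mu^2$. On a surface of constant mean curvature the Hopf differential is holomorphic. Unless it vanishes identically, the umbilics are therefore isolated, and away from them the metric $\mu\,ds^2$ is flat:
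$$\Delta\log\mu=2(H^2-\mu^2). \tag{2}$$

**2.4. Surfaces of gyroid type.** We say that an equivariantly immersed, connected, closed surface $\Sigma$ in $T$, with equivariant unit normal and constant $H\ge0$, has *gyroid type* if it has genus three and $\Sigma/G$ is a sphere with cone points of orders $2,2,2,3$.

The eight points with isotropy of order 3 are umbilics. Since the Hopf differential has eight zeros, these zeros are simple and there are no others. Hence $\mu\,ds^2$ descends to a flat metric on $\Sigma/G$ with four cone angles $\pi$. With this metric $\Sigma/G$ is a flat torus modulo $\pm1$.

**2.5. Lemma.** *A minimal surface of gyroid type with area less than 2.3 is a gyroid.*

*Proof.* The Gauss map has degree two and is branched over the eight vertices of the cube (cf. [Me]). By the Weierstrass representation the immersion is, up to translation, $\operatorname{Re}(\zeta\Phi)$, where $\Phi$ is the holomorphic null curve of the P surface and $\zeta\in\mathbf{C}$. Normalize $\Phi$ so that the area is $|\zeta|^2$.

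The numbers $\zeta$ for which all periods lie in $\Lambda$ form an additive group $L$. It contains the gyroids $\zeta_\pm=\sqrt{A_0}\,e^{\pm i\theta}$, which span a lattice $L_0$ of covolume $3/2$. Monotonicity in a ball of radius $\sqrt3/4$ shows that every nonzero $\zeta\in L$ has
$$|\zeta|^2\ge3\pi/16>0.589 .$$
So $L$ is a lattice. If $L_0$ had index at least 3 in $L$, Hermite's bound would give a nonzero $\zeta\in L$ with $|\zeta|^2\le1/\sqrt3<0.578$. If the index were 2, then $L$ would contain $\zeta_+/2$, $\zeta_-/2$, or $(\zeta_++\zeta_-)/2$, whose squared norms are at most $3q/4<0.587$. Hence $L=L_0$. Apart from $0$ and $\pm\zeta_\pm$, every element of $L_0$ has $|\zeta|^2\ge3q>2.3$.

# 3. Curvature of Stable Invariant Surfaces

Section 3 draws two consequences from stability, using only functions of $\mu$.

**3.1. Lemma (No concentration).** *A stable invariant surface of constant mean curvature with isolated umbilics satisfies*
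$$\langle\mu^4\rangle\le\tfrac{21}{4}\langle\mu^2\rangle^2 .$$

*Proof.* Rescale so that $\langle\mu\rangle=1$, and put $m_j=\langle\mu^j\rangle$. By (2),
$$\Delta\mu^2=4|\nabla\mu|^2+4\mu^2(H^2-\mu^2),$$
so $\langle|\nabla\mu|^2\rangle\le m_4$. The function $f=\mu-1$ is invariant and has mean zero. Thus (1) gives
$$m_4\le4m_3-2m_2 .$$
Let $x=m_2-1$ and $y=m_4-m_2^2$ be the variances of $\mu$ and $\mu^2$. Their covariance is $m_3-m_2$, so
$$y+x^2-1\le4\sqrt{xy}\le8x+y/2 .$$
Therefore
$$y\le2+16x-2x^2=\tfrac{17}4(1+x)^2-\tfrac14(5x-3)^2\le\tfrac{17}{4}m_2^2 .$$

**3.2. Proposition.** *The Euler characteristic $\chi$ of a minimizer $\Sigma\subset T$ is a negative multiple of 4. If $\chi=-4$, then $\Sigma$ has gyroid type.*

*Proof.* No component is planar, since it would cross one of its images under $G$. Locally constant functions in (1) now show that $\Sigma/G$ is connected. In particular all components of $\Sigma$ are congruent.

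Suppose $\chi>0$. By Hopf's theorem the components are round spheres. They enclose volume $1/4$, so $|\Sigma|\ge(36\pi/16)^{1/3}>1.9$, a contradiction.

Suppose $\chi=0$. We follow Ritoré and Ros [RR]. There are no umbilics, and $\langle\mu^2\rangle=H^2>0$. Put $w=\log(\mu/H)$ and $f=\sinh(w/2)$. By (2),
$$\Delta f+2(\mu^2+H^2)f=f\left(\tfrac14|\nabla w|^2+4\mu Hf^2\right).$$
If $w$ does not vanish identically, it changes sign, and a mean-zero combination of the positive and negative parts of $f$ violates (1). So $\mu\equiv H$, and $\Sigma$ consists of round cylinders. They enclose volume $1/4$ and have total length at least $\sqrt3/2$. Hence $|\Sigma|\ge(\pi\sqrt3/2)^{1/2}>1.6$, again a contradiction.

The isotropy group of a point of $\Sigma$ fixes the normal, so it is cyclic of order at most 3. If $\Sigma/G$ has genus $g$, with $n_2$ and $n_3$ cone points of orders 2 and 3, then
$$\chi=24(2-2g)-12n_2-16n_3 .$$
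This is a multiple of 4, and it equals $-4$ only for $(g,n_2,n_3)=(0,3,1)$. In that case, if $\Sigma$ were disconnected, it would have two components, each with stabilizer $A_4$. But in $A_4$ a product of three involutions cannot have order 3.

# 4. Genus and Mean Curvature

Proposition 4.1 comes from comparing the surfaces parallel to a minimizer with the first eigenvalue of $T$.

**4.1. Proposition.** *A minimizer has gyroid type and satisfies*
$$\int_{\Sigma/G}2H^2\le0.111 .$$

For this section multiply all lengths by $A=2|\Sigma|\le3.092$, so that $\Sigma$ has unit area per unit volume. The first eigenvalue then exceeds $\lambda=8.258$, and Gauss–Bonnet gives
$$\langle\mu^2\rangle-H^2=4\pi|\chi|/A^3\ge0.425\,|\chi| . \tag{3}$$

Let $\tau$ be the signed distance to $\Sigma$, positive outside $E$. Under normalized volume, $\tau$ has a distribution with mass $1/2$ on each side of 0. By the area formula for the normal exponential map, its density vanishes for $\tau<-1/H$ and elsewhere is at most
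$$\big\langle\,\big((1+H\tau)^2-\mu^2\tau^2\big)_+\big\rangle . \tag{4}$$
In particular $1/2\le\int_0^{1/H}(1-H\tau)^2d\tau$ if $H>0$, so $H\le2/3$.

Let $U(z)=(3z-z^3)/2$ on $[0,1]$, with $U=1$ for $z\ge1$. Given lengths $\ell_\pm>0$ and a function $a$ on $[-\ell_-,\ell_+]$, define
$$X_\pm=\ell_\pm\int_0^1\Big(\frac{U'^2}{\lambda\ell_\pm^2}+1-U^2\Big)a(\pm\ell_\pm z)\,dz-\frac12,\qquad
n_\pm=\frac12-\ell_\pm\int_0^1(1-U)\,a(\pm\ell_\pm z)\,dz .$$

**4.2. Lemma.** *If $a$ is at least the density of $\tau$, then for all $b_\pm>0$,*
$$B(a):=b_+^2X_++b_-^2X_-+(b_+n_+-b_-n_-)^2\ge0 .$$

*Proof.* Let $u=\pm b_\pm U(|\tau|/\ell_\pm)$ where $\pm\tau\ge0$, and let $c$ be the mean of $u$ on $T$. Then $-b_-/2\le c\le b_+/2$. By the eigenvalue bound, the mean of $|\nabla u|^2/\lambda-(u-c)^2$ is nonnegative.

Where $\tau>0$, write
$$-(u-c)^2=(b_+-u)(b_++u-2c)-(b_+-c)^2 .$$
The product on the right is nonnegative and vanishes for $\tau\ge\ell_+$. In its integral, and in that of $|\nabla u|^2$, we may therefore replace the density by $a$. So this side contributes at most $b_+^2X_++2cb_+n_+-c^2/2$. Likewise the other side contributes at most $b_-^2X_--2cb_-n_--c^2/2$. Add and maximize over $c$.

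**4.3. Some integrals.** We need the following moments on $[0,1]$.

| $W$ | $\int W$ | $\int zW$ | $\int z^2W$ |
|---|---|---|---|
| $U'^2$ | 6/5 | 3/8 | 6/35 |
| $1-U^2$ | 18/35 | 5/32 | 22/315 |
| $1-U$ | 3/8 | 1/10 | 1/24 |

To account for the positive part in (4) we use
$$\int_0^1W(z)\,(s^2z^2-1)_+\,dz\le\gamma s^4, \tag{5}$$
with $\gamma=0.0112$ for $W=U'^2$, and $\gamma=0.0044$ for $W=1-U^2$ and hence also for $W=1-U$.

To verify (5), put $t=1/|s|<1$. The left side divided by $s^4$ is, for the first two weights,
$$\tfrac3{140}t^2(1-t)^4(8+32t+24t^2+6t^3)$$
and
$$t^2\left(\tfrac{22}{315}-\tfrac{18}{35}t^2+\tfrac23t^3-\tfrac3{10}t^5+\tfrac3{35}t^7-\tfrac1{126}t^9\right).$$
Both are log-concave by Prékopa's theorem, being integrals of $t^2W(z)(z-t)(z+t)$ over $t<z<1$. Their maxima, attained between $t=0.40$ and $t=0.43$, are $0.01117\ldots$ and $0.00437\ldots$.

For $0\le\tau\le1$ write
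$$\big((1\pm H\tau)^2-\mu^2\tau^2\big)_+=(1\pm H\tau)^2-\mu^2\tau^2+e_\pm ,$$
where $e_\pm=\big((\mu\mp H)\tau-1\big)_+\big((\mu\pm H)\tau+1\big)$. Then
$$e_+\le(\mu^2\tau^2-1)_+,\qquad e_-\le\big((\mu+H)^2\tau^2-1\big)_+, \tag{6}$$
$$e_++e_-\le\big((\mu-H)^2\tau^2-1\big)_++\big((\mu+H)^2\tau^2-1\big)_+ . \tag{7}$$
For (7), split off from $e_\pm$ the term $\pm2H\tau((\mu\mp H)\tau-1)_+$. These two terms have nonpositive sum.

*Proof of Proposition 4.1.* Multiplying $\mu$ by a constant less than 1 increases (4) and preserves the inequality of Lemma 3.1. We may therefore lower $\langle\mu^2\rangle$ at will.

*Part I: $H<0.3$.* Suppose $0.3\le H\le2/3$. By (3) and Proposition 3.2 we may take $\langle\mu^2\rangle=1.79$. Choose
$$\ell_+=0.45,\quad\ell_-=0.65,\quad b_+=1,\quad b_-=2 .$$
On $[-\ell_-,\ell_+]$ the expression (4) is convex in $H$. Hence the density is at most a convex combination of $a_1$, the value of (4) at $H=0.3$, and $a_2=(1+2\tau/3)^2$. Since $B$ is a convex function of $a$, we contradict Lemma 4.2 by showing that $B(a_1)$ and $B(a_2)$ are negative.

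For $a_2$ the table gives
$$X_+<0.165,\quad X_-<-0.076,\quad 0.302<n_+<0.303,\quad 0.307<n_-<0.308 .$$
Thus $B(a_2)<0.165-0.304+0.314^2<0$.

The function $a_1$ is $1+0.6\tau-1.7\tau^2$ plus the averages of $e_\pm$. The polynomial alone gives
$$X_+<0.0739,\quad X_-<-0.0645,\quad n_+=0.3255\ldots,\quad n_-=0.3010\ldots .$$
By Lemma 3.1, $\langle\mu^4\rangle<16.83$. By Cauchy–Schwarz, $\langle\mu^3\rangle<5.49$ and $\langle\mu\rangle<1.34$. Hence $\langle(\mu+0.3)^4\rangle<24.55$.

By (5) and (6), the terms $e_\pm$ raise $X_\pm$ by at most
$$\ell_\pm^5\Big(\frac{0.0112}{\lambda\ell_\pm^2}+0.0044\Big)$$
times $16.83$ and $24.55$ respectively, that is, by less than $0.0035$ and $0.0217$. They lower $n_+$ and $n_-$ by less than $0.0014$ and $0.0126$. So $0.324<n_+<0.326$ and $0.288<n_-<0.302$, and
$$B(a_1)<0.0774-4(0.0428)+0.280^2<0 .$$

*Part II: $\chi=-4$.* Otherwise $|\chi|\ge8$, and by (3) we may take $\langle\mu^2\rangle=3.4+H^2\le3.49$. Let $a$ be (4), and choose $\ell_\pm=\ell=0.57$ and $b_\pm=1$. The polynomial part of $a$ is $1+2H\tau-3.4\tau^2$, whose linear term cancels in $X_++X_-$. By Lemma 3.1,
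$$\tfrac12\big\langle(\mu+H)^4+(\mu-H)^4\big\rangle=\langle\mu^4\rangle+6H^2\langle\mu^2\rangle+H^4<65.84 .$$
The table, (5), and (7) now give
$$\tfrac12(X_++X_-)<0.54809-3.4(0.02476)-0.5+0.000516(65.84)<-0.002 .$$
Also $|a(\tau)-a(-\tau)|\le4H|\tau|$, so $|n_+-n_-|\le4H\ell^2/10<0.039$. Hence $B(a)<-0.004+0.039^2<0$, a contradiction.

By Proposition 3.2, $\Sigma$ has gyroid type. Finally, $\Sigma/G$ has rescaled area $A^3/48$, so the scale-invariant integral of $2H^2$ is at most $0.09A^3/24<0.111$.

# 5. Strict Stability in Genus Three

In this section $\Sigma$ is any immersed surface of gyroid type, not assumed stable. Put
$$\varepsilon=\int_{\Sigma/G}2H^2,\qquad M=\int_{\Sigma/G}2\mu^2=\frac{2\pi}3+\varepsilon ,$$
where the last equality is Gauss–Bonnet.

**5.1. Proposition (Strict stability).** *If $\varepsilon\le0.111$, then $\Sigma$ is strictly stable, and*
$$\mu\le M\Big/\int_{\Sigma/G}\mu .$$

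Give $\Sigma/G$ the flat metric of 2.4, and let $c$ be the length of the shortest closed geodesic of the covering torus. Then $\Sigma/G$ is a cylinder of circumference $c$ and some height $d$, with each end folded onto a segment joining two cone points.

**5.2. Lemma.** *If $\varepsilon\le0.111$, then $d<0.9c$.*

*Proof.* Use flat coordinates $(u,v)\in\mathbf{R}\times[0,d]$, with $v=0$ the end that carries two cone points of order 2, one of them at $u=0$. Lift the strip to $\Sigma$, and let $N(u,v)$ be the unit normal. Then
$$N(u+c,v)=\rho N(u,v),\qquad N(-u,0)=\rho_1N(u,0),$$
where $\rho=\rho_2\rho_1$ is the product of the half-turns at those two cone points. The other end exhibits $\rho$ as a product of rotations of orders 2 and 3. So $\rho$ is nontrivial, of order $n\le4$, and its axis is perpendicular to that of $\rho_1$. Put $\alpha=2\pi/n\ge\pi/2$.

Let $l(v)$ be the length of one period of the spherical curve $N(\cdot,v)$. The area element of $\Sigma$ is $du\,dv/\mu$, so up to sign the area swept out on the sphere by one period is
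$$x(v)=\int_0^v\!\!\int_0^c\frac{\mu^2-H^2}{\mu}\,du\,dv .$$
We have $x(d)=\pi/3$ and $-\varepsilon/2\le x\le\pi/3+\varepsilon/2$. We claim that
$$l^2\ge\alpha^2-x^2 . \tag{8}$$

Let $z$ and $\varphi$ be height and longitude about the axis of $\rho$. By approximation we may assume that the curves at levels $0$ and $v$ miss the poles. The integral of $z\,d\varphi$ over a period vanishes at level 0, by the symmetry $\rho_1$. By Stokes's theorem, at level $v$ it equals $\pm x$ modulo $2\pi$. The integral of $d\varphi$ is $\pm\alpha$ modulo $2\pi$.

In proving (8) we may assume $l<\alpha$. Then the curve misses the equator, and lies, say, in $z>0$. The integral $s$ of $(1-z)\,d\varphi$ over a period satisfies
$$\alpha-|x|\le|s|\le l<\alpha .$$
Now $n$ periods form a closed curve in a hemisphere, of length $nl$ and algebraic area $ns$. The spherical isoperimetric inequality, applied to the level sets of the winding number, gives $(nl)^2\ge n|s|(4\pi-n|s|)$. Therefore $l^2\ge|s|(2\alpha-|s|)\ge\alpha^2-x^2$, which is (8).

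On the other hand $|N_u|\le(\mu+H)/\sqrt\mu$. By Cauchy–Schwarz,
$$l^2\le c\int_0^c\frac{(\mu+H)^2}{\mu}\,du=c\,(x'+r)+2Hc^2,\qquad r(v)=\int_0^c\frac{2H^2}\mu\,du .$$
Here $\int_0^dr\,dv=\varepsilon$, and $2Hcd=2H\int_{\Sigma/G}\mu\le\sqrt{\varepsilon M}<0.495$.

Suppose $d\ge0.9c$. Then $2Hc^2<0.55$, and (8) gives $1.917-x^2\le c(x'+r)$. Since $x^2<1.216$, division and integration yield
$$\frac dc\le\int_0^{\pi/3}\frac{dx}{1.917-x^2}+\frac{0.111}{1.917-1.216}<0.72+0.16<0.9,$$
a contradiction.

*Proof of Proposition 5.1. Part I: the flat quotient.* Scale the flat metric to have area 1. By Lemma 5.2, $c^2>1/0.9>M/2$. The covering torus has area 2 and first eigenvalue $\pi^2c^2\ge\pi^2M/2$.

A simple closed curve missing the cone points either separates them two and two, and then has length at least $c$, or bounds a disc containing at most one of them. In the latter case its squared length is at least $2\pi$ times the area of the disc. Hence the perimeter $P$ of a set of flat area $s$ satisfies
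$$P^2\ge\min\{c^2,\ 2\pi s,\ 2\pi(1-s)\}\ge2Ms(1-s). \tag{9}$$

Let $f^*$ denote the decreasing rearrangement of $f$ on $(0,1)$. The Dirichlet integral $\mathcal D=\int_{\Sigma/G}|\nabla f|^2$ is conformally invariant. By (9) and the coarea formula,
$$2M\int_0^1s(1-s)\,(f^{*\prime})^2\,ds\le\mathcal D . \tag{10}$$

*Part II: the distribution of curvature.* Let $V$ be the density of $2\mu^2dA$ with respect to flat area, and let $V_0=\max V$. Thus $V=2\mu\int_{\Sigma/G}\mu$, and $V$ has integral $M$.

By (2), the flux of $\nabla\log\mu$ into a superlevel set of flat area $s$ is at most the integral of $V$ over that set, hence at most $\min\{V_0s,M\}$. The coarea formula, Cauchy–Schwarz, and (9) give
$$-(\log V^*)'(s)\le\frac{\min\{V_0s,M\}}{2Ms(1-s)} . \tag{11}$$
The first alternative yields $V^*(s)\ge V_0(1-s)^{V_0/2M}$. Integrating, $M\ge V_0/(1+V_0/2M)$, that is,
$$V_0\le2M .$$
This is the asserted bound on $\mu$.

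Let $\nu$ be the original area measure on $\Sigma/G$, normalized to mass 1. Its flat density is proportional to $1/V$. By the second alternative in (11), the decreasing rearrangement of that density, divided by $\sqrt{(1-s)/s}$, is nondecreasing. Consequently a set of flat area $s$ has $\nu$-measure at most
$$R(s)=\frac2\pi\int_0^s\sqrt{\frac{1-t}t}\,dt\le\frac4\pi\sqrt s . \tag{12}$$

*Part III: the second variation.* Let $f$ be invariant with $\int f\,d\nu=0$, and let $\bar f$ be its flat mean. Apply (12) to the superlevel sets of $f$ and of $-f$, and use Cauchy–Schwarz and (10). This gives
$$\bar f^{\,2}\le\frac{\mathcal D}{2M}\int_0^1\frac{(R-s)^2}{s(1-s)}\,ds .$$
Put $s=(1-\cos y)/2$. Then $R-s=\pi^{-1}\sin y+p(y)$, where $p=y/\pi-(1-\cos y)/2$ is odd about $\pi/2$. The integral is
$$\frac4{\pi^2}+2\int_0^\pi\frac{p^2}{\sin y}\,dy=\frac4{\pi^2}+4\log2-1-\frac{14\zeta(3)}{\pi^2}<0.473,$$
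where we used $\int_0^\pi y(\pi-y)\csc y\,dy=7\zeta(3)$ and $\int_0^{\pi/2}y\cot y\,dy=\frac\pi2\log2$. With $V\le2M$ and the eigenvalue bound of Part I,
$$\int_{\Sigma/G}2\mu^2f^2\le2M\Big(\frac{2\mathcal D}{\pi^2M}+\bar f^{\,2}\Big)\le(0.406+0.473)\,\mathcal D .$$

If a set has flat area $s$ and $\nu$-measure $m$, then $m(1-m)\le\frac4\pi\sqrt{s(1-s)}$. This follows from (12), applied to the set if $m\ge s$ and to its complement otherwise. Write $f=\int(\mathbf 1_{\{f>t\}}-\nu\{f>t\})\,dt$. The triangle inequality in $L^2(\nu)$, Cauchy–Schwarz, and (10) give
$$\int f^2d\nu\le\frac{\mathcal D}{2M}\cdot\frac4\pi\int_0^1\frac{ds}{\sqrt{s(1-s)}}=\frac{2\mathcal D}M .$$
Hence $\int_{\Sigma/G}2H^2f^2\le(2\varepsilon/M)\mathcal D\le0.101\,\mathcal D$. Altogether
$$\int_{\Sigma/G}2(\mu^2+H^2)f^2\le0.98\,\mathcal D .$$

# 6. The Gyroid Minimizes Area

**6.1. Theorem (Least-area property of the gyroid).** *Let $E\subset\mathbf{R}^3$ be a set of locally finite perimeter and volume fraction 1/2, invariant under the group $G=I4_132$ with unit cubic cell. Then the perimeter of $E$ per unit volume is at least*
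$$\tfrac32(q+1/q)=3.0914\ldots,$$
*with equality only if $E$ is, up to a null set, bounded by a gyroid.*

*6.1.1. Remark.* The theorem leaves open other volume fractions. It also leaves open the Schwarz P and D surfaces, for whose groups the estimates of Section 4 are too weak.

*Proof of Theorem 6.1.* Let $\Sigma_0\subset T$ be a minimizer. By Proposition 4.1 it has gyroid type and $\varepsilon\le0.111$. If it is minimal, Lemma 2.5 finishes the proof. So suppose that $h_0=2H>0$. By Part I of the proof of Proposition 4.1, $h_0\le0.6\times3.092<1.856$.

By Proposition 5.1 and the implicit function theorem, $\Sigma_0$ lies in a smooth family of equivariant immersions of constant mean curvature. Parametrize the family by the enclosed algebraic volume $v\ge1/4$. Write $h=2H$, and let $S$ be the area, so that $S'=h$.

The normal velocity $u$ has integral 1 and solves $\Delta u+2(\mu^2+H^2)u=-h'$. By stability it minimizes $\int|\nabla u|^2-2(\mu^2+H^2)u^2$ among invariant functions of integral 1, and the minimum is $h'$. Comparison with the constant $1/S$ and Gauss–Bonnet give
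$$h'\le-\frac{h^2S+16\pi}{S^2}. \tag{13}$$

While $h>0$, it follows that $(h^2S)'\le-h^3$. So $\varepsilon=h^2S/48$ decreases, and Proposition 5.1 continues to apply. Inequality (13) also shows that $h^2/2-16\pi/S$ decreases. Hence
$$\frac1S\ge\frac1{1.546}-\frac{h_0^2}{32\pi},\qquad S<1.64 .$$
Using (13) once more,
$$v-\tfrac14\le\frac{h_0(1.64)^2}{16\pi}<0.1 .$$

The curvature stays bounded. Indeed $S$ and $\langle\mu^2\rangle$ are bounded away from zero. Lemma 3.1 and Hölder's inequality give $\langle\mu\rangle^2\ge\frac4{21}\langle\mu^2\rangle$, and then Proposition 5.1 bounds $\mu$.

With area and curvature bounded, the immersions subconverge smoothly, after reparametrization, at the end of any interval of existence on which $h>0$. The limit has gyroid type and $\varepsilon\le0.111$. It is therefore strictly stable, and the family extends through it. So the family continues until $h=0$, which occurs at some volume
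$$\tfrac14<v_1<0.35 .$$

The final surface is minimal, has gyroid type, and has area less than $1.64$. By Lemma 2.5 it is a gyroid. Two integral 3-chains in $T$ with the same boundary differ by an integer multiple of $T$, so any chain bounded by a gyroid has algebraic volume $1/4$ modulo $1/2$. This contradicts the bounds on $v_1$. Hence $h_0=0$, and $\Sigma_0$ is a gyroid.
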